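\documentclass[a4paper,reqno,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsthm,amsfonts,amssymb,amsmath}
\usepackage{hyperref}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{remarks}{Remarks}
\numberwithin{equation}{section}

\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BF}{\mathbb{F}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\Ql}{\overline{\mathbb{Q}}_\ell}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CO}{\mathcal{O}}
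\newcommand{\CX}{\mathcal{X}}
\newcommand{\DM}{\mathrm{DM}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Speh}{\mathrm{Speh}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\lra}{\longrightarrow}
\DeclareMathOperator{\Spd}{Spd}

\title{Motives, Tate Classes and Line Bundles on the Drinfeld Tower}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the motives of all spaces in the Drinfeld and Lubin--Tate towers, over any non-archimedean local field and in any dimension. With $\overline{\BQ}$-coefficients they are direct sums of shifted half-integral Tate twists. We also prove the analogue of the Tate conjecture for the Drinfeld tower. For odd $n$, it follows that the supercuspidal local Langlands and Jacquet--Langlands correspondences for $\GL_n$ are realised in motivic cohomology. For $n=3$ they are realised by line bundles on affinoid subdomains. The main step is a local argument which shows that these motives are generated by products of curves over $\overline{\BF}_p$.
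\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Fix a non-archimedean local field $F$ with uniformiser $\varpi$ and residue field $\BF_q$ of characteristic $p$, and an integer $n=d+1\geq 2$. Let $C$ be the completion of an algebraic closure of $F$, and let $k$ be its residue field. Drinfeld's symmetric space $\Omega$ is the complement in $\BP^d_C$ of all $F$-rational hyperplanes. Drinfeld \cite{Dri76} constructed a tower of finite \'etale coverings
\[
\Omega\longleftarrow \CM_0\longleftarrow \CM_1\longleftarrow \CM_2\longleftarrow\cdots
\]
with commuting actions of $G=\GL_n(F)$ and $D^\times/\varpi^\BZ$. Here $D$ is the central division algebra over $F$ of invariant $1/n$, and $\CM_m$ is the quotient by $\varpi^\BZ$ of the Rapoport--Zink space of level $m$. The tower descends to $F$, so the Weil group $W_F$ acts as well.

Junger \cite{Jun23} proved that $\Pic(\Omega)=0$. For $n=2$, Ardakov and Wadsley \cite{AW23} classified the torsion equivariant line bundles with connection on $\Omega$, and Linden \cite{Lin25} classified all equivariant line bundles. Taylor \cite{Tay24} described the equivariant bundles on $\Omega$ which come from the tower. Much less is known about line bundles, or cycles of higher codimension, on the coverings themselves. Taylor \cite{Tay23} found non-trivial $p$-torsion in $\Pic(\CM_1)$.

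There is a reason to expect far more. The supercuspidal part of the $\ell$-adic cohomology of the tower lies in degree $d$ and realises the local Langlands correspondence. After a Tate twist by $d/2$, the Weil group acts on it through a finite quotient at each level. For odd $n$ it therefore consists of \emph{Tate classes}, i.e.\ classes fixed by an open subgroup of finite index in $W_F$. We show that all of these classes are motivic, and we determine the entire motive of the tower.
\medskip

We work with Scholze's Berkovich motives \cite{Sch24} with coefficients in $\Lambda=\overline{\BQ}$. Let $h_c(X)$ be the motive whose realisations are the compactly supported cohomology of $X$. For a supersingular elliptic curve $E$ over $k$, the motive $h^1(E)[1]$ has endomorphism algebra $M_2(\Lambda)$. It is the sum of two copies of an invertible motive with square $\Lambda(-1)$. We denote this motive by $\Lambda(-\frac12)$, and its $w$-th power by $\Lambda(-\frac w2)$.

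\begin{maintheorem}\label{ThmA}
Let $X$ be one of the coverings $\CM_m$, or a Lubin--Tate space over $C$ of height $n$ and arbitrary finite level. Then $h_c(X)$ is a direct sum of motives $\Lambda(-\frac w2)[-a]$ with $a,w\in\BZ$. If $n$ is odd, only even $w$ occur.
\end{maintheorem}

Letting $U$ run through the affinoid subdomains of $\CM_m$, we put
\[
A^i(\CM_m)=\Big(\varprojlim_U H^{2i}\big(U,\Lambda(i)\big)\Big)^{\mathrm{sm}},\qquad A^i=\varinjlim_m A^i(\CM_m).
\]
Here $H^{2i}(U,\Lambda(i))$ is motivic cohomology, and ``sm'' denotes the $G$-smooth vectors.

For a positive divisor $s$ of $n$, let $\CC_s$ be the set of irreducible supercuspidal $\Ql$-representations $\tau$ of $\GL_{n/s}(F)$ whose central character satisfies $\omega_\tau(\varpi)^s=1$. Attached to $\tau$ are its Langlands parameter $\sigma(\tau)$, the Speh representation $\Speh_s(\tau)$ of $G$, and the Jacquet--Langlands transfer $\rho_s(\tau)$ to $D^\times$ of the generalised Steinberg representation $\mathrm{St}_s(\tau)$. We use the unitary normalisations, so that $\Speh_1(\tau)=\mathrm{St}_1(\tau)=\tau$.

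\begin{maintheorem}\label{ThmB}
Let $\ell\neq p$ and $i\geq 0$.
\begin{enumerate}
\item[(i)] For every $m$, the cycle class map is an isomorphism from $A^i(\CM_m)\otimes_\Lambda\Ql$ onto the space of $G$-smooth Tate classes in $H^{2i}(\CM_m,\Ql(i))$.
\item[(ii)] We have $A^i=0$ unless $s=n-2i$ is a positive divisor of $n$. In that case, as representations of $G\times D^\times\times W_F$,
\[
A^i\otimes_\Lambda\Ql\;\cong\;\bigoplus_{\tau\in\CC_s}\Speh_s(\tau)\otimes\rho_s(\tau)^\vee\otimes\sigma(\tau)^\vee .
\]
\end{enumerate}
\end{maintheorem}

Thus for odd $n$ the space $A^{(n-1)/2}$, whose definition does not involve $\ell$, realises both correspondences for all supercuspidal representations of $G/\varpi^\BZ$. In codimension one the result can be stated without motives.

\begin{maintheorem}\label{ThmC}
Let $P=\varinjlim_m\big(\varprojlim_{U\subset\CM_m}(\Pic(U)\otimes\Lambda)\big)^{\mathrm{sm}}$. The first Chern class induces an isomorphism
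\[
P\otimes_\Lambda\Ql\;\cong\;
\begin{cases}
\bigoplus_{\tau\in\CC_1}\tau\otimes\rho_1(\tau)^\vee\otimes\sigma(\tau)^\vee & \text{if } n=3,\\[2pt]
\bigoplus_{\tau\in\CC_2}\Speh_2(\tau)\otimes\rho_2(\tau)^\vee\otimes\sigma(\tau)^\vee & \text{if } n=4,\\[2pt]
0&\text{otherwise.}
\end{cases}
\]
\end{maintheorem}

\begin{remarks}
(i) Theorems \ref{ThmA} and \ref{ThmB} use the Tate conjecture for abelian varieties over finite fields. By Milne \cite{Mil99} this follows from the Hodge conjecture for CM abelian varieties, which is proved in the recent preprint \cite{Ope26}. Theorem \ref{ThmC}, Theorem \ref{ThmB} for $i\leq1$ or $n\leq 4$, and our main geometric result, Theorem \ref{Thm-abelian}, do not depend on \cite{Ope26}.

(ii) The group $H^{2i}(U,\Lambda(i))$ plays the role of a Chow group of the reduction of $U$. In Theorem \ref{ThmC} the tensor product is taken before the inverse limit. We do not claim that the denominators stay bounded as $U$ grows.
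\end{remarks}

For $n=2$ and odd $q$, Weinstein \cite{Wei16} constructed semistable models of the Lubin--Tate tower, and their components are supersingular curves. In higher dimension, affinoids with explicit reduction have been found for particular families of supercuspidal representations, see for instance \cite{Yos10,BW16,IT20,Oni26}. Theorem \ref{ThmA} is a motivic counterpart of Weinstein's theorem in every dimension. Its proof needs neither models of the tower nor the theory of types. Scholze \cite{Sch25} used Berkovich motives to show that the Fargues--Scholze parameters are independent of $\ell$. His constructions are linear over the category of all motives over $k$. To our knowledge it was not known which of these motives occur in the towers.

\subsection*{Overview of the Proof}
At infinite level the two towers coincide. Their components are copies of the space $Y_n$ of tuples $(u_1,\ldots,u_n)$ of sections of the bundle $\CO(1/n)$ on the Fargues--Fontaine curve with a prescribed non-zero determinant. The cokernel of $u_1$ is $\CO(1/(n-1))$. Consequently, a pro-finite \'etale covering of $Y_n$ is an $F^{n-1}$-torsor over the product of a curve with $Y_{n-1}$ (Proposition \ref{Prop-torsor}).

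It is enough to treat one character of $F^{n-1}$ at a time (Lemma \ref{Lem-characters}). The local system attached to a character depends on a point of $Y_{n-1}$ only through a single non-zero section of $\CO(1/(n-1))$. The space of such sections is $\Spd k(\!(x)\!)$, which is a point with residue field $k$. Hence the family of curves over which we integrate is pulled back from a single curve, and semistable reduction expresses its motive through \emph{constant} curves over $k$ (Lemma \ref{Lem-kernel}). By induction, $h_c(Y_n)$ is generated by products of $n-1$ curves over $k$ (Theorem \ref{Thm-abelian}).

For such motives, motivic cohomology can be read off from the $\ell$-adic realisation (Theorem \ref{Thm-comparison}). Boyer's description of the $\ell$-adic cohomology then gives the three theorems.

Dividing by a section and taking a Fourier transform is the method of Drinfeld and Laumon \cite{Lau87}. Ansch\"utz and Le Bras \cite{AL21a,AL21b} brought it to the Fargues--Fontaine curve. Bonnaf\'e and Rouquier \cite{BR06} found related products of curves in unipotent quotients of Deligne--Lusztig varieties. Our contribution is to use this method to control motives, through the constancy explained above.

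\subsection*{Notation and Conventions}
We fix a prime $\ell\neq p$, an embedding $\Lambda\subset\Ql$ and a square root of $q$ in $\Lambda$. Rigid spaces are identified with their diamonds. Products of v-sheaves are taken over $\Spd k$. We let $L$ be the completion of an algebraic closure of $k(\!(x)\!)$, and $\psi_0\colon F\to\Lambda^\times$ a non-trivial smooth character.

We write $\DM(Z)$ for the category of motives on a v-stack $Z$, and $\DM(C)$ for $\DM(\Spd C)$. For $f\colon Z\to\Spd C$ we put $h_c(Z,M)=f_!M$ and $h_c(Z)=f_!\Lambda$, and likewise over $L$. The cohomological motive of a smooth projective variety $V$ over $k$ is denoted by $h(V)$, and so are its pullbacks. Appendix \ref{App} lists the properties of motives that we use.

\section{Motives of Curves and of Torsors}

\begin{definition}
For a v-stack $Z$ over $k$ and $j\geq0$, let $\CA_j(Z)\subset\DM(Z)$ be the full subcategory generated under colimits and shifts by the motives $h(\Gamma_1\times\cdots\times\Gamma_j)$, where the $\Gamma_a$ are smooth projective curves over $k$. Put $\CA_j=\CA_j(\Spd C)$. Let $\CA\subset\DM(C)$ be generated in the same way by all integral Tate twists of objects of all the $\CA_j$.
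\end{definition}

These categories are closed under direct summands, and $\CA$ is closed under tensor products. The category $\CA_1(Z)$ contains $\Lambda$ and $\Lambda(-1)$. For $Z$ over $C$, the projection formula gives $h_c(Z,h(\Gamma))=h(\Gamma)\otimes h_c(Z)$. Hence
\begin{equation}\label{Eq-projection}
h_c(Z)\in\CA_j\ \text{ and }\ M\in\CA_1(Z)\quad\Longrightarrow\quad h_c(Z,M)\in\CA_{j+1}.
\end{equation}

\subsection{Curves}

\begin{lemma}\label{Lem-curves}
If $Y$ is a smooth analytic curve without boundary over $L$, then $h_c(Y)\in\CA_1(\Spd L)$.
\end{lemma}
\begin{proof}
An open disc or an open annulus is the complement in $\BP^1$ of one or two closed discs or points. By excision its motive lies in $\CA_1(\Spd L)$.

By the semistable reduction theorem, in the form \cite[Thm.\ 5.1.14]{Duc}, the Berkovich space $Y$ contains a closed discrete set of points of type $2$ whose complement is a disjoint union of open discs and open annuli. By excision again, it remains to treat the motive of one such point $y$. This motive depends only on the completed residue field $\mathcal H(y)$ as a valued extension of $L$.

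The residue field of $\mathcal H(y)$ is $k(\Gamma)$ for a smooth projective curve $\Gamma$ over $k$. Let $y'$ be the point of $(\Gamma_L)^{\mathrm{an}}$ which reduces to the generic point of $\Gamma$. Lift a separating transcendental element of $k(\Gamma)$ to $\mathcal H(y)$ and to $\mathcal H(y')$. Both fields then become finite extensions of the completion of $L(T)$ for the Gauss norm. That field is stable, so both extensions are unramified. As they have the same residue extension, $\mathcal H(y)\cong\mathcal H(y')$. Finally, the complement of $y'$ in $(\Gamma_L)^{\mathrm{an}}$ is a disjoint union of open discs. The motive of $y'$ is therefore built from $h(\Gamma)$ and $\Lambda(-1)$.
\end{proof}

\begin{lemma}\label{Lem-kernel}
Let $\CL$ be the rank one local system attached to $\psi_0$ and an $F$-torsor over $\Spd L\times\Spd L$. Then $\pr_{2,!}\CL\in\CA_1(\Spd L)$.
\end{lemma}
\begin{proof}
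We view the product as a space over its second factor. It is a torsor under the absolute Galois group of $k(\!(x)\!)$ over $\Spd k(\!(x)\!)\times\Spd L$, which is the punctured open unit disc over $L$. This disc is an increasing union of relatively compact open annuli $R$. It suffices to treat $h_c(\widetilde R,\CL)$, where $\widetilde R$ is the preimage of $R$.

Choose a closed annulus $R'\supset R$ in the punctured disc. Its preimage $\widetilde R'$ is a limit of finite \'etale coverings $R'_j\to R'$. Let $H_0\subset\ker\psi_0$ be a compact open subgroup. The discrete group $F/H_0$ is the union of its finite subgroups $\Delta$. Since all the spaces are quasi-compact and quasi-separated, we have (see \cite[\S14]{Sch17})
\[
H^1_{\text{\'et}}\big(\widetilde R',F/H_0\big)=\varinjlim_{j,\Delta}H^1_{\text{\'et}}(R'_j,\Delta).
\]
Let $R_j\subset R'_j$ be the preimage of $R$. We conclude that $\CL|_{\widetilde R}$ comes from a character of the Galois group of a finite \'etale covering $Y\to R_{j_0}$, for some $j_0$. Thus $h_c(\widetilde R,\CL)$ is a direct summand of
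\[
h_c\big(Y\times_{R_{j_0}}\widetilde R\big)=\varinjlim_{j} h_c\big(Y\times_{R_{j_0}}R_j\big),
\]
and Lemma \ref{Lem-curves} applies to each term.
\end{proof}

\subsection{Torsors}
For a torsor $\widetilde Y\to Y$ under a locally profinite group and a smooth representation $W$ of that group, let $\underline W\in\DM(Y)$ be the associated local system, see \S\ref{App-torsors}.

\begin{lemma}\label{Lem-characters}
Let $Y$ be partially proper and of finite dimension over $C$, and let $\widetilde Y\to Y$ be a torsor under $H=F^r$. If $h_c(Y,\underline\psi)\in\CA_j$ for every smooth character $\psi\colon H\to\Lambda^\times$, then $h_c(\widetilde Y)\in\CA_j$.
\end{lemma}
\begin{proof}
The category $\DM(C)$ is compactly generated, and $\CA_j$ is generated by compact objects. Hence the Verdier quotient $\mathcal Q=\DM(C)/\CA_j$ is compactly generated, and the quotient functor preserves colimits. For a compact object $K$ of $\mathcal Q$, put
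\[
\Phi(W)=\Hom_{\mathcal Q}\big(K,h_c(Y,\underline W)\big).
\]
This functor is additive, commutes with filtered colimits and vanishes on characters. Since $h_c(\widetilde Y)=h_c(Y,\underline{C_c^\infty(H)})$, we must show that $\Phi(C_c^\infty(H))=0$.

The Fourier transform identifies $C_c^\infty(H)$ with $C_c^\infty(\widehat H)$, on which $a\in H$ acts by multiplication with the function $\psi\mapsto\psi(a)$. This is a direct sum of representations $C^\infty(S)$ with $S\subset\widehat H$ compact open. For $\psi\in S$, the colimit of the restrictions $C^\infty(S')$ over the compact open neighbourhoods $S'\subset S$ of $\psi$ is the character $\psi$. So a given $\xi\in\Phi(C^\infty(S))$ restricts to zero near each point of $S$. By compactness there is a finite partition $S=\bigsqcup S_a$ into compact open sets on each of which $\xi$ restricts to zero. As $\Phi(C^\infty(S))=\bigoplus_a\Phi(C^\infty(S_a))$, we get $\xi=0$.
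\end{proof}

\section{The Tower at Infinite Level}

\subsection{A Fibration in Curves}
For a perfectoid space $S$ over $k$, let $\CX_S$ be the relative Fargues--Fontaine curve for $F$. Let $\CE_r=\CO(1/r)$ be the stable bundle of rank $r$ and degree $1$, and fix isomorphisms $\det\CE_r\cong\CE_1$. Let $B_r$ be the v-sheaf $S\mapsto H^0(\CX_S,\CE_r)$, and let $B_r^\times$ be the complement of the zero section.

By \cite[Prop.\ II.2.5]{FS21} we have $B_r\cong\Spd k[\![x^{1/p^\infty}]\!]$, and so $B_r^\times\cong\Spd k(\!(x)\!)$. This gives maps
\[
\eta_r\colon\Spd L\lra B_r^\times
\]
which are torsors under a profinite group. By the same reference, $H^0(\CX_S,\CO)=\underline F(S)$, and $H^1(\CX_S,\CO)$ vanishes pro-\'etale locally on $S$.

Fix a non-zero section $t$ of $\CE_1$ on $\CX_{C^\flat}$ which vanishes at the point given by the untilt $C$. For $r\geq1$ define
\[
Y_r=\{u_1\wedge\cdots\wedge u_r=t\}\subset (B_r)^r\times\Spd C .
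\]
This is a closed subspace of a perfectoid open polydisc, and $\SL_r(F)$ acts on it. For non-zero $c\in F^r$, the section $c\cdot u=\sum c_au_a$ is non-zero at every point of $Y_r$. Let
\[
Y_r(c)=Y_r\times_{B_r^\times}\Spd L
\]
be the fibre product of $c\cdot u$ and $\eta_r$. It is a torsor over $Y_r$ under a profinite group.

\begin{lemma}\label{Lem-sequence}
For $r\geq2$ there is an exact sequence of vector bundles on $\CX_L$
\[
0\lra\CO\xrightarrow{\ \eta_r\ }\CE_r\xrightarrow{\ \theta\ }\CE_{r-1}\lra0
\]
which is compatible with the fixed isomorphisms $\det\CE_r\cong\CE_1\cong\det\CE_{r-1}$.
\end{lemma}
\begin{proof}
The saturation of the image of $\eta_r$ is a line bundle $\CO(a)$ with $a\geq0$. Stability gives $a<1$. Hence $a=0$, and the cokernel $Q$ of $\eta_r$ is a vector bundle of rank $r-1$ and degree $1$. By the classification of vector bundles \cite[Thm.\ II.2.14]{FS21}, $Q$ is a direct sum of stable bundles $\CO(\lambda)$. Each of them is a quotient of $\CE_r$ and so has positive degree. There is therefore just one summand, and $Q\cong\CE_{r-1}$.

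A choice of this isomorphism yields an automorphism of $\CE_1$ on determinants, i.e.\ an element of $F^\times$. The group $\mathrm{Aut}(\CE_{r-1})$ consists of the units of a central division algebra over $F$ and acts on $\det\CE_{r-1}$ by the reduced norm. The reduced norm is surjective, so we can arrange that this element is $1$.
\end{proof}

The sequence shows that the induced $F$-linear map
\begin{equation}\label{Eq-theta}
\theta\colon\Spd L\times B_r\lra\Spd L\times B_{r-1}
\end{equation}
is an $F$-torsor. Let $\CL_r$ be the local system attached to it and to $\psi_0$. Write $e_1=(1,0,\ldots,0)\in F^r$.

\begin{proposition}\label{Prop-torsor}
For $r\geq2$, the space $Y_r(e_1)$ is an $F^{r-1}$-torsor over $\Spd L\times Y_{r-1}$. For $c\in F^{r-1}$, the local system attached to the character $a\mapsto\psi_0(c\cdot a)$ is the pullback of $\CL_r$ along $(b,v)\mapsto(b,c\cdot v)$.
\end{proposition}
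\begin{proof}
A point of $Y_r(e_1)$ over $C$ consists of a point $b$ of $\Spd L$ and sections $u_2,\ldots,u_r$ of $\CE_r$ with $\eta_r(b)\wedge u_2\wedge\cdots\wedge u_r=t$. By Lemma \ref{Lem-sequence}, this equation is equivalent to $\theta(u_2)\wedge\cdots\wedge\theta(u_r)=t$. Hence $Y_r(e_1)$ is the restriction to $\Spd L\times Y_{r-1}$ of the $(r-1)$-st power of \eqref{Eq-theta} over $\Spd L$. The map $(u_2,\ldots,u_r)\mapsto\sum_a c_{a-1}u_a$ covers $v\mapsto c\cdot v$ and is equivariant for the homomorphism $c\colon F^{r-1}\to F$. This proves the second claim.
\end{proof}

\subsection{Generation by Products of Curves}

\begin{proposition}\label{Prop-induction}
For all $r\geq1$ and all non-zero $c\in F^r$, the motives $h_c(Y_r(c))$ and $h_c(Y_r)$ lie in $\CA_{r-1}$.
\end{proposition}
\begin{proof}
The second motive is a direct summand of the first, which we treat by induction on $r$. The space $Y_1(c)$ is the product of $\Spd C$ with a profinite set, so its motive is a direct sum of copies of $\Lambda$.

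Let $r\geq2$. Since $\SL_r(F)$ is transitive on non-zero vectors, it is enough to consider $Y_r(e_1)$. By Proposition \ref{Prop-torsor} and Lemma \ref{Lem-characters}, we must show that
\[
h_c(\Spd L\times Y_{r-1},\underline\psi)\in\CA_{r-1}
\]
for each character $\psi(a)=\psi_0(c\cdot a)$ with $c\in F^{r-1}$. Put $c'=c$ if $c\neq0$, and let $c'$ be any non-zero vector otherwise. Write $Z=Y_{r-1}(c')$, and let $\beta\colon Z\to\Spd L$ be the projection. The motive in question is a direct summand of $h_c(\Spd L\times Z,\underline\psi)$.

On $\Spd L\times Z$ we have $\underline\psi=(\mathrm{id}\times\beta)^*\CL$ for a local system $\CL$ as in Lemma \ref{Lem-kernel}. Indeed, by Proposition \ref{Prop-torsor} we can take $\CL=(\mathrm{id}\times\eta_{r-1})^*\CL_r$ if $c\neq0$, and $\CL=\Lambda$ if $c=0$. Base change now gives
\[
h_c(\Spd L\times Z,\underline\psi)=h_c\big(Z,\beta^*\pr_{2,!}\CL\big).
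\]
Since $\beta$ is a map over $k$, Lemma \ref{Lem-kernel} shows that $\beta^*\pr_{2,!}\CL\in\CA_1(Z)$. By induction $h_c(Z)\in\CA_{r-2}$, and we conclude by \eqref{Eq-projection}.
\end{proof}

Let $\CM_\infty=\varprojlim_m\CM_m$. For a compact open subgroup $K\subset G$, let $\mathrm{LT}_K$ be the quotient by $\varpi^\BZ$ of the Lubin--Tate space over $C$ of height $n$ and level $K$. The full Lubin--Tate space is a disjoint union of copies of $\mathrm{LT}_K$.

\begin{theorem}\label{Thm-abelian}
The motive $h_c(\CM_\infty)=\varinjlim_m h_c(\CM_m)$ lies in $\CA_d$. All $h_c(\CM_m)$ and $h_c(\mathrm{LT}_K)$ are direct summands of it, and so lie in $\CA_d$ too.
\end{theorem}
\begin{proof}
The Lubin--Tate space of infinite level over $C$ is the locus in $(B_n)^n\times\Spd C$ where $u_1\wedge\cdots\wedge u_n\in F^\times t$, see \cite[Thm.\ 2.7.3]{Wei16} and \cite[\S6.4]{SW13}. It is equivariantly isomorphic to the Drinfeld space of infinite level, see \cite{FGL08} and \cite[\S7.2]{SW13}. Rescaling $u_1$ identifies it with $Y_n\times\underline{F^\times}$. The central element $\varpi$ multiplies the determinant by $\varpi^{\pm n}$. Therefore $\CM_\infty\cong Y_n\times\underline S$, where $S\subset F^\times$ is the compact set of elements of valuation $0,\ldots,n-1$.

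It follows that $h_c(\CM_\infty)$ is a direct sum of copies of $h_c(Y_n)$, and Proposition \ref{Prop-induction} applies. The remaining claims hold because $\CM_\infty$ is a torsor under a profinite group over each $\CM_m$ and each $\mathrm{LT}_K$.
\end{proof}

\section{Comparison with $\ell$-adic Cohomology}

\subsection{Products of Curves over $k$}
For an $\ell$-adic vector space with an action of some power of Frobenius, the superscript $[1]$ denotes the sum of the generalised eigenspaces whose eigenvalues are roots of unity.

The Tate conjecture in codimension $i$ for a smooth projective variety $V$ over $k$ says that algebraic cycles span the classes in $H^{2i}(V,\Ql(i))$ which are fixed by a power of Frobenius. It holds for all abelian varieties over $k$ by \cite{Ope26,Mil99}. Hence it holds for products of curves. The following consequence goes back to Soul\'e, Geisser and Kahn \cite{Sou84,Gei98,Kah03}. We recall the argument.

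\begin{proposition}\label{Prop-finitefield}
Let $V$ be a product of $e$ smooth projective curves over $k$. For all $i,j\in\BZ$, realisation gives an isomorphism
\[
H^j\big(V,\Lambda(i)\big)\otimes_\Lambda\Ql\xrightarrow{\ \sim\ }H^j\big(V,\Ql(i)\big)^{[1]} .
\]
\end{proposition}
\begin{proof}
Choose a finite field $\BF_{q'}$ over which the curves are defined and have rational points. Enlarge it so that each Frobenius eigenvalue on $H^*(V)$ which is $q'^i$ times a root of unity equals $q'^i$. The Frobenius endomorphism $\varphi$ of the Chow motive $h(V)$ is killed by a separable polynomial. For a curve this holds because $\varphi$ is central in the semisimple endomorphism algebra of the Jacobian, and the property passes to tensor products. So $h(V)=M\oplus M'$, where $M$ is the summand on which $\varphi=q'^i$.

The endomorphism $\varphi^a$ acts by $q'^{ai}$ on the motivic cohomology of weight $i$ of $V$ over $\BF_{q'^a}$. Hence $M'$ contributes to neither side. The Tate conjecture in codimensions $i$ and $e-i$ provides morphisms over $k$
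\[
\Lambda(-i)[-2i]^{\oplus b}\lra M\lra\Lambda(-i)[-2i]^{\oplus b}
\]
which are isomorphisms on $\ell$-adic cohomology. Their composite is invertible. The complementary summand of $M$ has zero cohomology, so it vanishes by Kimura's nilpotence theorem \cite[Prop.\ 7.5]{Kim05}. It remains to note that $H^*(k,\Lambda(0))$ is $\Lambda$ in degree $0$.
\end{proof}

\begin{remark}\label{Rmk-divisors}
If $i\leq1$ or $e\leq3$, this proof needs the Tate conjecture only in codimensions $0$, $1$, $e-1$ and $e$. These cases follow from Tate's theorem \cite{Tat66} and the hard Lefschetz theorem.
\end{remark}

\subsection{Motives over $C$}
A compact motive $M\in\DM(C)$ has an $\ell$-adic realisation $M_\ell$ with cohomology groups $H^j_\ell(M)$. It carries an action of the Galois group of every sufficiently large finite extension $F'$ of $F$, see \S\ref{App-realisation}. Let $I_{F'}$ be the inertia group. Using continuous cohomology, put
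\[
T^j(M)=\varinjlim_{F'}H^j(I_{F'},M_\ell)^{[1]} .
\]
This is a cohomological functor. By Grothendieck's monodromy theorem, for a sufficiently small open subgroup $I$ of inertia there is a natural exact sequence
\begin{equation}\label{Eq-T}
0\lra\big(H^{j-1}_\ell(M)(-1)_I\big)^{[1]}\lra T^j(M)\lra\big(H^j_\ell(M)^I\big)^{[1]}\lra0 .
\end{equation}
A morphism $\Lambda\to M[j]$ is defined over some $F'$. Its realisation is a class in Galois cohomology, whose restriction to $I_{F'}$ is fixed by Frobenius. We obtain a morphism of cohomological functors
\[
\cl\colon\Hom(\Lambda,M[j])\otimes_\Lambda\Ql\lra T^j(M).
\]
We extend $H^j_\ell$, $T^j$, $\cl$ and \eqref{Eq-T} to all of $\DM(C)$ by filtered colimits.

\begin{theorem}\label{Thm-comparison}
The map $\cl$ is an isomorphism for all $M\in\CA$ and all $j$. For $M\in\CA_e(i)$ with $i\leq1$ or $e\leq3$, the proof does not use \cite{Ope26}.
\end{theorem}
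\begin{proof}
Both sides are cohomological and commute with direct sums. So we may take $M=h(V)(i)$ for a product $V$ of $e$ curves. By \eqref{Eq-nearby},
\[
\Hom(\Lambda,M[j])=H^j(V,\Lambda(i))\oplus H^{j-1}(V,\Lambda(i-1))\cup[\varpi].
\]
The complex $M_\ell$ is pulled back from a finite field, so inertia acts trivially on it. Also, $[\varpi]$ realises to the Kummer class of $\varpi$, which spans $H^1(I_{F'},\Ql(1))$. Hence
\[
T^j(M)=H^j(V,\Ql(i))^{[1]}\oplus H^{j-1}(V,\Ql(i-1))^{[1]}\cup[\varpi],
\]
and $\cl$ respects the two decompositions. Now apply Proposition \ref{Prop-finitefield} and Remark \ref{Rmk-divisors}.
\end{proof}

\begin{corollary}\label{Cor-split}
Let $M\in\CA$.
\begin{enumerate}
\item[(i)] If $H^*_\ell(M)=0$, then $M=0$.
\item[(ii)] Suppose that each $H^a_\ell(M)$, with its germ of a Galois action, is a direct sum of characters $\Ql(-\frac w2)$. Then $M$ is the corresponding direct sum of the motives $\Lambda(-\frac w2)[-a]$.
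\end{enumerate}
\end{corollary}
\begin{proof}
(i) Let $K=h(V)(i)$ be a generator of $\CA$. By Poincar\'e duality $K^\vee\otimes M\in\CA$, and this motive has zero realisation. By \eqref{Eq-T} and Theorem \ref{Thm-comparison}, $\Hom(K,M[j])=0$ for all $j$. Hence $M=0$.

(ii) The motive $M(\frac w2)$ lies in $\CA$. By \eqref{Eq-T} and Theorem \ref{Thm-comparison}, the realisations of the morphisms $\Lambda(-\frac w2)[-a]\to M$ span the $\Ql(-\frac w2)$-isotypic part of $H^a_\ell(M)$. For each pair $(a,w)$ choose morphisms whose realisations form a basis. The cone of the sum of all of them lies in $\CA$ and has zero realisation. It vanishes by (i).
\end{proof}

\section{Tate Classes and Line Bundles}

\subsection{The Motive of the Tower}
We need non-abelian Lubin--Tate theory in all degrees. In this generality it is due to Boyer \cite{Boy09}, building on \cite{HT01}. It is transferred to the Drinfeld tower by \cite{FGL08}. See \cite[\S4.1]{Dat07} for an account.

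\begin{theorem}\label{Thm-Boyer}
Let $H^a_c=\varinjlim_mH^a_c(\CM_m,\Ql)$. Then $H^a_c=0$ for $a<d$, and for $j\geq0$
\[
H^{d+j}_c\cong\bigoplus_{s\mid n,\ s>j}\ \bigoplus_{\tau\in\CC_s}\pi_{s,j}(\tau)\otimes\rho_s(\tau)^\vee\otimes\sigma(\tau)^\vee\big(-\tfrac{n-s}2-j\big)
\]
as representations\footnote{We normalise the three actions so that this formula holds. Other conventions replace $\tau$ by its contragredient in some of the factors, and Theorems \ref{ThmB} and \ref{ThmC} then change in the same way.} of $G\times D^\times\times W_F$. The $\pi_{s,j}(\tau)$ are irreducible, and $\pi_{s,s-1}(\tau)=\Speh_s(\tau)$.
\end{theorem}

Only finitely many $\tau$ contribute at each level $m$. Each $\sigma(\tau)$ is irreducible with determinant of finite order, so it has finite image. On an open subgroup of finite index in $W_F$, the summand for $(s,j,\tau)$ is thus a multiple of $\Ql(-\frac w2)$, where
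\begin{equation}\label{Eq-weights}
w=n-s+2j\leq d+j,\qquad\text{with equality if and only if } j=s-1 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{ThmA}]
By Lemma \ref{Lem-exhaustion} we have $H^a_\ell(h_c(\CM_\infty))=H^a_c$. Therefore $h_c(\CM_\infty)$ and all its direct summands satisfy the hypothesis of Corollary \ref{Cor-split} (ii). Theorem \ref{Thm-abelian} now gives the decomposition. If $n$ is odd, then so is each divisor $s$ of $n$, and $w$ is even by \eqref{Eq-weights}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmB}]
Fix $m$. By Theorem \ref{Thm-abelian}, $h_c(\CM_m)$ is a filtered colimit of objects $K_\alpha$ of the thick subcategory generated by the motives of products of $d$ curves. By Poincar\'e duality for these products, the motives $M_\alpha=K_\alpha^\vee(-d)[-2d]$ lie in the same subcategory. Lemma \ref{Lem-exhaustion} gives an isomorphism of pro-vector spaces
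\[
\big(H^{2i}(U,\Lambda(i))\big)_U\cong\big(\Hom(\Lambda,M_\alpha(i)[2i])\big)_\alpha .
\]
By Theorem \ref{Thm-comparison}, the terms on the right become $T^{2i}(M_\alpha(i))$ after tensoring with $\Ql$. In particular they are finite-dimensional. Thus the inverse limit of the left side is the full linear dual of
\[
A'=\varinjlim_U H^{2i}(U,\Lambda(i))^\vee,\qquad\text{and}\qquad A'\otimes_\Lambda\Ql=\varinjlim_\alpha T^{2i}(M_\alpha(i))^\vee .
\]
Put $i'=d-i$. We dualise \eqref{Eq-T} and pass to the colimit. Since an open subgroup of inertia acts trivially on $H^*_c(\CM_m,\Ql)$, we obtain the exact sequence
\[
0\lra H_c^{2i'}\big(\CM_m,\Ql(i')\big)^{[1]}\lra A'\otimes_\Lambda\Ql\lra H_c^{2i'+1}\big(\CM_m,\Ql(i'+1)\big)^{[1]}\lra0 .
\]
The last term is the part of weight $2i'+2$ in degree $2i'+1$, which is zero by \eqref{Eq-weights}. So the first map is an isomorphism. It is the transpose of the cycle class map. That map is functorial in $U$, and hence equivariant for $G\times D^\times\times W_F$.

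In particular $A'$ is a smooth admissible representation of $G$, and $A^i(\CM_m)$ is its contragredient. For admissible representations, taking the contragredient commutes with extension of scalars. On the other hand, $H^{2i}(\CM_m,\Ql(i))=\varprojlim_UH^{2i}(U,\Ql(i))$ is the dual of $H^{2i'}_c(\CM_m,\Ql(i'))$. Its Tate classes form the dual of the direct summand $H^{2i'}_c(\CM_m,\Ql(i'))^{[1]}$. This proves (i).

By \eqref{Eq-weights}, this summand consists of the terms with $j=s-1$ and $d+j=2i'$, that is, with $s=n-2i$. For these terms the Tate twists cancel. We take contragredients, pass to the colimit over $m$, and replace $\tau$ by $\tau^\vee$. This gives (ii).

Theorem \ref{Thm-comparison} was used only for objects of $\CA_d(i)$. So \cite{Ope26} is not needed if $i\leq1$ or $d\leq3$.
\end{proof}

\subsection{Line Bundles}

\begin{lemma}\label{Lem-Pic}
For a reduced affinoid space $U$ over $C$, there is a natural isomorphism $\Pic(U)\otimes\Lambda\cong H^2(U,\Lambda(1))$. It identifies the first Chern class with the cycle class map.
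\end{lemma}
\begin{proof}
Let $|U|$ be the Berkovich space of $U$. Let $\CO^{\times\times}\subset\CO^\times$ be the sheaf on $|U|$ of functions $f$ with $|f-1|<1$ at every point. By (M4), $H^2(U,\BQ(1))$ is the first arc-cohomology group of $\overline{\mathbb G}_m\otimes\BQ$.

Consider the derived pushforward of $\overline{\mathbb G}_m\otimes\BQ$ to $|U|$. By continuity, its stalk at $y$ is the Galois cohomology of $\mathcal H(y)$ with coefficients in a discrete $\BQ$-vector space. This vanishes in positive degrees. Taking norms shows that in degree $0$ it is $\big(\mathcal H(y)^\times/(1+\mathfrak m_y)\big)\otimes\BQ$, where $\mathfrak m_y$ is the valuation ideal. This is also the stalk of $(\CO^\times/\CO^{\times\times})\otimes\BQ$. As $|U|$ is compact, we obtain
\[
H^2(U,\Lambda(1))=H^1\big(|U|,\CO^\times/\CO^{\times\times}\big)\otimes\Lambda .
\]
Since $H^1(|U|,\CO^\times)=\Pic(U)$, it remains to show that $H^j(|U|,\CO^{\times\times})$ is torsion for $j\geq1$.

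Represent a class by a \v Cech cocycle $f$ for a finite covering by affinoid subdomains whose interiors cover $|U|$. By compactness $\|f-1\|<1$, so $f^{p^a}\to1$ as $a\to\infty$. Thus it suffices to show that a cocycle $1+z$ is a coboundary when $\varepsilon=\|z\|$ is small. The additive \v Cech complex $(\check C^\bullet(\CO),\delta)$ is exact in positive degrees by Tate's acyclicity theorem. Its differentials are strict by the open mapping theorem. The cocycle condition gives $\|\delta z\|\leq\varepsilon^2$. Hence there is a cochain $g$ with $\|g\|=O(\varepsilon)$ and $\|z-\delta g\|=O(\varepsilon^2)$, where the constants depend only on the covering. Dividing $1+z$ by the multiplicative coboundary of $1+g$ gives a cocycle at distance $O(\varepsilon^2)$ from $1$. For small $\varepsilon$ the iteration of this step converges, so $1+z$ is a coboundary.

The compatibility with Chern classes follows from the Kummer sequence, because $1+\CO_{<1}$ is uniquely $\ell$-divisible.
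\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmC}]
By Lemma \ref{Lem-Pic} we have $P=A^1$. The integer $n-2$ is a positive divisor of $n$ exactly for $n=3$ and $n=4$. Now apply Theorem \ref{ThmB}.
\end{proof}

\appendix

\section{Berkovich Motives}\label{App}

\subsection{The Formalism}
For a small v-stack $Z$, we let $\DM(Z)$ be the category $\mathcal D^{\mathrm{oc}}_{\mathrm{mot}}(Z,\Lambda)$ of \cite[\S12]{Sch24} and \cite[\S2]{Sch25}. It is an overconvergent variant of the theory of Ayoub, Gallauer and Vezzani \cite{AGV22}, and it is invariant under tilting. We use the following results from these papers.

\begin{enumerate}
\item[(M1)] $\DM$ is a six-functor formalism with v-descent. For the partially proper maps $f$ of finite dimension considered above, $f_!$ commutes with colimits and satisfies base change and the projection formula. The functor $h_c$ satisfies excision for closed subsets of the Berkovich space and takes increasing unions of open subsets to colimits. Closed discs have motive $\Lambda$. The cohomology of affinoid spaces of bounded dimension commutes with filtered colimits of coefficients and takes cofiltered limits of such spaces to colimits (continuity). If $f$ is the structure map of a space which is \'etale and partially proper over $\mathbb A^d$, then $f^!=f^*(d)[2d]$.

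\item[(M2)] $\DM(\Spd k)$ is Voevodsky's category of motives over $k$ with coefficients in $\Lambda$ \cite[Prop.\ 1.13]{Sch24}.

\item[(M3)] $\DM(C)$ is compactly generated, and its compact objects are the dualisable ones \cite[Thm.\ 1.12]{Sch24}. We have $C^\flat\cong L$. Hence $\DM(C)$ is monoidally equivalent to the category of motives $M$ over $k$ with a locally nilpotent operator $N\colon M\to M(-1)$, see \cite[Thm.\ 1.14]{Sch24} and \cite{BGV23}. Pullback from $k$ corresponds to $N=0$. In particular $\DM(C)$ is generated by the $h(V)(i)$ with $V$ smooth projective over $k$, and
\begin{equation}\label{Eq-nearby}
\Hom_{\DM(C)}\big(\Lambda,h(V)(i)[j]\big)=H^j(V,\Lambda(i))\oplus H^{j-1}(V,\Lambda(i-1))\cup[\varpi].
\end{equation}
Here $[\varpi]$ spans $H^1(C,\Lambda(1))=|C^\times|\otimes\Lambda$.

\item[(M4)] The theory is defined with integral coefficients. There $\BZ(1)[1]$ is the arc-sheaf $\overline{\mathbb G}_m=\mathbb G_m/(1+\CO_{<1})$, and effective motives embed fully faithfully into all motives \cite[Prop.\ 1.6, Thm.\ 1.9]{Sch24}. With coefficients in $\BZ/\ell^a$ one recovers overconvergent \'etale sheaves, compatibly with $\otimes$, $f^*$ and $f_!$, see \cite[Prop.\ 12.3]{Sch24} and \cite[\S2]{Sch25}.
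\end{enumerate}

\subsection{Local Systems}\label{App-torsors}
Let $f\colon\widetilde Y\to Y$ be a torsor under a locally profinite group $H$. A smooth representation $W$ of $H$ over $\Lambda$ gives a descent datum on the constant motive $W$ on $\widetilde Y$, and hence an object $\underline W\in\DM(Y)$. The functor $W\mapsto\underline W$ is additive and commutes with filtered colimits, as one checks on $\widetilde Y$. Base change identifies $f_!\Lambda$ with $\underline{C_c^\infty(H)}$.

If $H$ is profinite, it follows that $f_!\Lambda$ is the colimit of the pushforwards from the finite subcoverings, and that it contains $\Lambda$ as a direct summand. By the projection formula, $h_c(Y,M)$ is then a direct summand of $h_c(\widetilde Y,f^*M)$ for every $M$.

\subsection{Realisation}\label{App-realisation}
The generators in (M3) descend to finite extensions $F'$ of $F$. By continuity, morphisms over $C$ between dualisable motives over $F'$ form the colimit of the morphisms over the finite extensions of $F'$. So the category of compact objects of $\DM(C)$ is the colimit of the categories of dualisable objects over the fields $F'$. Together with $\ell$-adic completion and (M4), this defines the exact tensor functor $M\mapsto M_\ell$ on compact motives, with its germ of a Galois action.

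The space $\CM_m$ is finite \'etale over $\Omega\subset\mathbb A^d$. It is exhausted by affinoid subdomains $U_\nu$, defined over $F$, such that $U_\nu$ lies in the Berkovich interior $U_{\nu+1}^\circ$ of $U_{\nu+1}$.

\begin{lemma}\label{Lem-exhaustion}
Write $h_c(\CM_m)$ as a filtered colimit of compact motives $K_\alpha$. Then the ind-objects $(K_\alpha)_\alpha$ and $(h_c(U_\nu^\circ))_\nu$ are isomorphic. Moreover:
\begin{enumerate}
\item[(i)] $H^j_\ell(h_c(\CM_m))=H^j_c(\CM_m,\Ql)$, compatibly with the germs of the Galois actions.
\item[(ii)] The pro-vector spaces $\big(H^j(U_\nu,\Lambda(i))\big)_\nu$ and $\big(\Hom(K_\alpha(d)[2d],\Lambda(i)[j])\big)_\alpha$ are isomorphic, compatibly with realisation.
\end{enumerate}
\end{lemma}
\begin{proof}
For $M\in\DM(C)$, adjunction and (M1) give
\begin{equation}\label{Eq-adjunction}
\Hom\big(h_c(U_\nu^\circ),M\big)=H^0\big(U_\nu^\circ,M(d)[2d]\big).
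\end{equation}
Restriction from $U^\circ_{\nu+1}$ to $U^\circ_\nu$ factors through the cohomology of $U_\nu$, which commutes with filtered colimits in $M$. Apply this to $M=h_c(U^\circ_{\nu+1})$, written as a filtered colimit of compact objects. It shows that $h_c(U^\circ_\nu)\to h_c(U^\circ_{\nu+1})$ factors through a compact object. So $(h_c(U_\nu^\circ))_\nu$ is isomorphic to an ind-system of compact objects with colimit $h_c(\CM_m)$. This proves the first claim.

The same factorisations exist over $F$ and with integral coefficients. By (M4), the realisation of $h_c(\CM_m)$ is therefore, Galois-equivariantly,
\[
\varinjlim_\nu\Big(R\varprojlim_aR\Gamma_c(U^\circ_\nu,\BZ/\ell^a)\Big)\otimes_{\BZ_\ell}\Ql=R\Gamma_c(\CM_m,\Ql).
\]
This is (i). The systems $(U_\nu)$ and $(U_\nu^\circ)$ are interleaved, so (ii) follows from the first claim and \eqref{Eq-adjunction}.
\end{proof}

\end{document}
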